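# The absolute difference Galois group of a function field of one variable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a function field of one variable over an algebraically closed field of characteristic zero, with an endomorphism of infinite order. We prove that every embedding problem with connected kernel for linear difference equations over $K$ has a proper solution. This solves the inverse Galois problem for $q$-difference, Mahler and elliptic difference equations. We then determine the absolute difference Galois group of $K$ as a free product, which is the difference analogue of Matzat's conjecture.

## 1. Introduction

Throughout, $C$ is algebraically closed of characteristic $0$ and $\kappa=|C|$. Let $K=C(X)$, where $X$ is a smooth projective curve, and let $\sigma=f^*$, where $f:X\to X$ is nonconstant and of infinite order. Then $K^\sigma=C$. Algebraic groups are linear, and are defined over $C$ unless stated otherwise. Representations are finite-dimensional.

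A *difference module* is a finite-dimensional $K$-space $M$ with an isomorphism $M\to\sigma^*M$. In a basis it is a system $\sigma(y)=Ay$ with $A\in GL_m(K)$, taken up to $A\mapsto\sigma(R)^{-1}AR$. These modules form a Tannakian category. By an argument of Deligne it has a fibre functor over $C$, unique up to isomorphism ([Co, §6.4], [W2]). Its group $\Gamma_K$ is the *absolute difference Galois group* of $K$. The algebraic quotients of $\Gamma_K$ are the Galois groups of the individual equations.

### Previous results

For differential equations, Matzat conjectured that the absolute Galois group is a free proalgebraic group. This was proved by Bachmayr–Harbater–Hartmann–Wibmer [BHHW] for $C(x)$ with $C$ of infinite transcendence degree, and by Feng–Wibmer [FW] in general.

For difference equations the following was known.

* **The shift $x\mapsto x+1$.** Van der Put and Singer [PS] conjectured that $G$ is a Galois group over $C(x)$ exactly when $G/G^\circ$ is cyclic. After partial results in [PS, F1], this was proved in Feng's recent paper [F2].
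* **$q$-difference equations.** For $C=\mathbb C$ and $|q|\ne1$ there are analytic realization results for connected groups ([Et], [PS, Ch. 12], [RS]). Ramis and Sauloy [RS] solved the local inverse problem for integral slopes and obtained a partial solution of the global one. They conjectured [RS, §5] that for every such $q$, every connected group is the group of a regular rational system.
* **Mahler equations.** Poulet [Po] proved a density theorem in the regular singular case and named the inverse problem as an expected application.

I know of no earlier complete solution of the inverse problem in any case but the shift, and of no determination of $\Gamma_K$ in any case.

### New results

Call a subgroup of an affine group scheme *large* if it is the intersection of the kernels of fewer than $\kappa$ representations.

**Theorem A.** *Let $\alpha:G\to H$ be a surjection of algebraic groups with connected kernel $N$. Let $\beta:\Gamma_K\to H$ be surjective, and let $\Delta\subset\ker\beta$ be a large subgroup of $\Gamma_K$. Then there is $\gamma:\Gamma_K\to G$ with $\alpha\gamma=\beta$ and $\gamma(\Delta)=N$. In particular, $\gamma$ is surjective.*

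**Theorem B.** *An algebraic group $G$ is a difference Galois group over $K$ if and only if $G/G^\circ$ is. In the classical cases the condition is as follows, where $q$ is not a root of unity and $p\ge2$.*

| $X$ | $f$ | condition on $G/G^\circ$ |
|---|---|---|
| $\mathbb P^1$ | $x+1$ | cyclic |
| $\mathbb P^1$ | $qx$ | abelian, with at most 2 generators |
| $\mathbb P^1$ | $x^p$ | generated by $a,b$ with $bab^{-1}=a^p$ |
| elliptic | non-torsion translation | abelian, with at most 3 generators |
| elliptic | multiplication by $p$ | generated by $a_1,a_2,b$ with $a_1a_2=a_2a_1$ and $ba_ib^{-1}=a_i^p$ |

*Moreover, for $f(x)=qx$ every connected $G$ is the group of a system with $A(0)=A(\infty)=1$.*

The first row is Feng's theorem. The last sentence proves the conjecture of Ramis and Sauloy, and also covers $|q|=1$.

The *free product* of a family of affine group schemes is the Tannaka group of the category of finite-dimensional spaces with an action of each member, all but finitely many acting trivially. Write $G^{*\kappa}$ for the free product of $\kappa$ copies of $G$. Call an algebraic group *virtually toric* if its identity component is a torus. Let $Q(\Gamma)$ be the inverse limit of the virtually toric quotients of $\Gamma$. The group $Q(\Gamma_K)$ involves only finite covers and first-order equations on them (§6).

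**Theorem C.** *For every $(K,\sigma)$ as above,*
$$\Gamma_K\cong Q(\Gamma_K)*\mathbb G_a^{*\kappa}.$$
*For $K=C(x)$ and $f(x)=x+1$, $qx$ or $x^p$,*
$$\Gamma_K\cong\Gamma_0*\mathbb G_m^{*\kappa}*\mathbb G_a^{*\kappa}.$$
*For the shift, $\Gamma_0$ is the proalgebraic completion $\mathbb Z^{\rm alg}$ of $\mathbb Z$. In the other two cases, it is the absolute difference Galois group of $C((x))$.*

For example, systems $y(x+1)=A(x)y(x)$ form a tensor category equivalent to that of vector spaces equipped with one automorphism, $\kappa$ gradings by $\mathbb Z$ and $\kappa$ nilpotent endomorphisms. Almost all of these gradings and endomorphisms are trivial, and there are no relations. The isomorphisms in Theorem C are not canonical.

Connectedness of $N$ cannot be dropped from Theorem A. For the shift, the character defined by $\sigma(y)=xy$ has no square root, because every $\sigma(g)/g$ has degree $0$. In particular, this $\Gamma_K$ is not a free proalgebraic group.

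### Method

We follow Arinkin and Borodin [AB] in viewing an equation as a d-connection and in studying families with prescribed singularities and formal type. Two of their observations drive the proof.

First, modifications move singularities along orbits. The total singularity on an orbit is therefore an invariant, and we use it to make $\gamma(\Delta)$ infinite (§2).

Second, the degree of an invariant line subbundle is determined by its singularities and formal type. This gives the irreducibility lemma of [AB], and a similar identity is used in [F2]. Here it gives a degree bound that is uniform in a family. We exclude lines of bounded degree by letting the singularities collide (§3).

## 2. Singularities along an orbit

Let $d=\deg f$. Since $f$ has infinite order, $X$ has genus at most $1$. Fix a dense open subset $J\subset X$ which is a one-dimensional group variety, as follows.

* If $d=1$, take $J=\mathbb G_a$, $\mathbb G_m$ or an elliptic curve, so that $f$ is translation by a point $\tau$ of infinite order.
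* If $d\ge2$, take $J=\mathbb G_a$ in genus $0$ and $J=X$ in genus $1$.

We write $J$ additively. Its translations extend to $X$ and fix $\partial=X\setminus J$ pointwise. The group $J(C)$ has rank $\kappa$. This is elementary except for elliptic curves over countable $C$, where it is a theorem of Frey and Jarden [FJ].

The *grand orbit* of $u$ is the set of $x$ with $f^i(x)=f^j(u)$ for some $i,j\ge0$. For $T\subset X(C)$, call $u\in J(C)$ *$T$-free* if its forward orbit is infinite and its grand orbit contains no point of $T$ and no critical point of $f$.

**Lemma 2.1.** *If $|T|<\kappa$, there are infinitely many $T$-free points.*

*Proof.* Each grand orbit is countable, and so is the set of preperiodic points. This settles the case of uncountable $C$. If $d=1$, use the rank of $J(C)$.

In the remaining case $T$ is finite and $d\geq 2$. Take a finitely generated field $F\subset C$ over which $X$, $f$, a nonconstant $z\in K$, the critical points and the points of $T$ are all defined. The degree over $F$ of a point in the grand orbit of an $F$-point is a product of integers at most $d$.

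Fix a prime $\ell>d$. Infinitely many elements of $C$ have degree $\ell$ over $F$. Their preimages under $z$ have bounded degree divisible by $\ell$, so they avoid these grand orbits. Only finitely many points of bounded degree are preperiodic, by the Northcott property over finitely generated fields [Mo]. ∎

For a vector or matrix, let $v_x$ be the least order at $x$ of its entries. For $A\in GL_m(K)$ put
$$\delta_x(A)=\max\{-v_x(A),-v_x(A^{-1})\}\ge0 .$$
Call $x$ *singular* for $A$ if $\delta_x(A)>0$, that is, if $A\notin GL_m(\mathcal O_x)$. We have $\delta_x(AB)\le\delta_x(A)+\delta_x(B)$ and $\delta_x(A^{-1})=\delta_x(A)$.

A *chain* through a free point $u$ is a sequence $(x_j)_{j\in\mathbb Z}$ with $x_0=u$ and $f(x_j)=x_{j+1}$. Its points are distinct and noncritical. Fix a chain. For a module $M$ with matrix $A$, put
$$A_k=\sigma^{2k-1}(A)\cdots\sigma(A)A,\qquad \delta(M)=\delta_{x_{-k}}(A_k)\quad(k\gg0).$$
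This is a variant of van Hoeij's valuation growth [vH].

The number is independent of large $k$, since the outer factors of $A_{k+1}=\sigma^{2k+1}(A)\sigma(A_k)A$ are nonsingular at $x_{-k-1}$. It is independent of the basis, since a change of basis replaces $A_k$ by $\sigma^{2k}(R)^{-1}A_kR$. It vanishes if $A$ is nonsingular on the chain, and subadditivity gives
$$\delta(M)\ \ge\ \delta_{x_0}(A)-\sum_{j\ne0}\delta_{x_j}(A).\tag{1}$$

Block triangular matrices show that $\delta$ does not increase on passing to subquotients. Smith normal form gives
$$\delta(M^\vee)=\delta(M),\qquad \delta(M\oplus M')=\max\{\delta(M),\delta(M')\},$$
$$\delta(M\otimes M')\le\delta(M)+\delta(M'),\qquad\delta(\mathrm{Sym}^kM)=k\,\delta(M).$$

From now on we identify modules with representations of $\Gamma_K$.

**Lemma 2.2.** *Let $\Delta$ be the common kernel of a family of modules with $\delta=0$. If $\delta(M)>0$, then $\Delta$ acts on $M$ through an infinite group.*

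*Proof.* The family generates the representations of $\Gamma_K/\Delta$ under sums, tensor products, duals and subquotients. So all of these have $\delta=0$.

Suppose that $\Delta$ acts on $M$ through a finite group. Then $\mathrm{Sym}\,M$ is a finite module over its $\Delta$-invariants. So there is $k_0$ such that, for all large $k$, $\mathrm{Sym}^kM$ is a quotient of
$$\bigoplus_{j\le k_0}\mathrm{Sym}^jM\otimes(\mathrm{Sym}^{k-j}M)^\Delta .$$
Hence $k\delta(M)\le k_0\delta(M)$ for all large $k$, and $\delta(M)=0$. ∎

## 3. Removing invariant lines

An *invariant line* of $A$ is a submodule of rank one. It is spanned by a vector $s\neq0$ with $As=c\,\sigma(s)$ for a scalar $c\ne0$.

**Lemma 3.1.** *Let $F=C((t))$ with $\sigma(t)=qt$, $t/(1+t)$ or $t^p$, and let $A\in GL_m(F)$.*

*(a) There is $\nu$ such that, for every matrix $n\equiv1\pmod{t^\nu}$, we have $An=\sigma(R)^{-1}AR$ for some $R\in GL_m(C[[t]])$.*

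*(b) In the first two cases put $\mathcal U=1+tC[[t]]$ and $\mathcal U=1+t^2C[[t]]$, respectively. The scalars $c$ such that $As=c\,\sigma(s)$ for some $s$ with $v(s)=0$ form finitely many classes modulo $\mathcal U$.*

*Proof.* (a) Put $\psi(Y)=A^{-1}\sigma(Y)A$. With $R=1+Y$ and $n=1+Z$, the equation becomes
$$(1-\psi)Y=(1+\psi(Y))Z .$$
It suffices to find a $C$-linear right inverse $\mathcal I$ of $1-\psi$, defined on matrices of large valuation, which lowers valuations by a bounded amount. Indeed, for $v(Z)$ large the map $Y\mapsto\mathcal I((1+\psi(Y))Z)$ is then a contraction of $t\,\mathrm{Mat}_m(C[[t]])$.

If $\sigma(t)=t^p$, take $\mathcal I=\sum_{j\ge0}\psi^j$.

Otherwise $\sigma$ is an automorphism. Let $\mathcal R=F[\sigma]$ be the ring of difference operators, and write $\psi=\Psi\sigma$ with $\Psi\in GL_{m^2}(F)$. The right module $\mathcal R^{m^2}/(1-\Psi\sigma)\mathcal R^{m^2}$ is the image of $F^{m^2}$, as one sees by lowering the degree in $\sigma$. So it is finite-dimensional over $F$. For each standard basis vector $\mathbf e_j$ there are therefore $0\ne L_j\in\mathcal R$ and $P_j\in\mathcal R^{m^2}$ with $(1-\psi)P_j=\mathbf e_jL_j$.

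Put $\vartheta=\sigma$ in the first case and $\vartheta=t^{-1}(\sigma-1)$ in the second. Then $\vartheta t^k=\lambda_kt^k+O(t^{k+1})$, where the numbers $\lambda_k=q^k$, respectively $\lambda_k=-k$, are distinct. Writing $L_j$ as a polynomial in $\vartheta$ gives
$$L_jt^k=w_j(\lambda_k)\,t^{k+l_j}+O(t^{k+l_j+1})$$
with a nonzero polynomial $w_j$ and an integer $l_j$. Thus $L_j:t^kC[[t]]\to t^{k+l_j}C[[t]]$ is bijective for large $k$. Take $\mathcal I=\sum_jP_jL_j^{-1}\mathrm{pr}_j$.

(b) By Jordan–Hölder, the invariant lines lie in finitely many isomorphism classes. Fix one class, represented by $c_1\in F^\times$. Then $s=gw$ with $Aw=c_1\sigma(w)$, and $c=c_1g/\sigma(g)$. The solutions $w$ form a $C$-space of dimension at most $m$, so $v(g)=-v(w)$ takes at most $m$ values. The class of $g/\sigma(g)$ modulo $\mathcal U$ depends only on $v(g)$. ∎

**Proposition 3.2.** *Let $A\in GL_m(K)$. Let $e_1,\dots,e_r\in\mathrm{Mat}_m(K)$ be nilpotent with $\bigcap\ker e_i=0$, and let $|T|<\kappa$. Then there are $\phi_1,\dots,\phi_r\in K$ such that:*

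1. *$\phi_i$ has exactly one pole $u_i$, and $u_i$ is $(T\cup\{u_1,\dots,u_{i-1}\})$-free;*
2. *$\phi_ie_i$ vanishes on $\partial$;*
3. *$A\exp(\phi_1e_1)\cdots\exp(\phi_re_r)$ has no invariant line.*

*Proof.* Let $S$ be a finite set containing $\partial$, the singular points of $A$, the poles of the $e_i$, and the points $x$ where $\bigcap\ker e_i(x)\ne0$. Choose $\phi\in K$ whose only pole is $0\in J$ and which vanishes to high order on $\partial$. For $(u,\epsilon)\in J^r\times\mathbb G_m$ put
$$B=B_{u,\epsilon}=A\prod_{i=1}^r\exp\big(\epsilon\,\phi(x-u_i)\,e_i\big).$$
We take the order of vanishing so high that condition 2 holds and, when $d=1$, Lemma 3.1(a) applies to $B$ at each point of $\partial$. This choice does not depend on $(u,\epsilon)$.

**Step 1: a uniform degree bound.** For $0\ne s\in K^m$ put $\operatorname{div}s=\sum_xv_x(s)[x]$ and $h(s)=-\deg\operatorname{div}s$. The number $h(s)$ depends only on the line $Ks$. We claim that there are $h_0$ and a finitely generated subgroup $\Lambda\subset J(C)$ with the following property.

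> Suppose that $u_1,\dots,u_r\in J(C)\setminus S$ are distinct and, if $d=1$, are $\mathbb Z$-linearly independent modulo $\Lambda$. Then every invariant line $Ks$ of $B$ has $h(s)\le h_0$.

Let $Bs=c\,\sigma(s)$ and $E=\operatorname{div}(Bs)-\operatorname{div}s$. The coefficient of $E$ at $x$ has absolute value at most $\delta_x(B)$. Hence
$$E=E_0+\sum_i m_i[u_i],$$
where $E_0$ is supported on $S$, and $E_0$ and the $m_i$ range over finite sets independent of $(u,\epsilon)$. Also
$$E=\operatorname{div}c+f^*\operatorname{div}s-\operatorname{div}s.\tag{2}$$
If $d\ge2$, taking degrees gives $(d-1)h(s)=-\deg E$, which proves the claim.

Let $d=1$. Scale $s$ so that $v_b(s)=0$ for all $b\in\partial$. For a divisor $D$, let $\operatorname{sum}D\in J(C)$ be the sum, in the group law, of its part supported on $J$. Since $f^*[x]=[x-\tau]$, equation (2) gives the degree formula
$$h(s)\,\tau=\sum_im_iu_i+\operatorname{sum}E_0-\operatorname{sum}\operatorname{div}c.\tag{3}$$

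The last term lies in a finite set independent of $(u,\epsilon)$. For an elliptic curve it is $0$ by Abel's theorem. On $\mathbb P^1$ it is determined by the classes of $c$ modulo $\mathcal U$ at the points of $\partial$:

* for $\mathbb G_a$, we have $c=c_0x^k(1-(\operatorname{sum}\operatorname{div}c)\,x^{-1}+\cdots)$;
* for $\mathbb G_m$, it is $(-1)^{v_0(c)+v_\infty(c)}$ times the ratio of the leading coefficients of $c$ at $0$ and at $\infty$.

At each $b\in\partial$, Lemma 3.1(a) gives $A(Rs)=c\,\sigma(Rs)$ with $v_b(Rs)=0$. So Lemma 3.1(b), applied to the fixed matrix $A$, leaves finitely many classes.

Thus $h(s)\tau-\sum m_iu_i$ lies in a fixed finite set $\Sigma$. Let $\Lambda$ be generated by $\Sigma$ and $\tau$. Independence forces all $m_i=0$, so $h(s)\tau\in\Sigma$. As $\tau$ has infinite order, $h(s)$ is bounded.

**Step 2: the generic member has no invariant line.** Let $\Omega$ be the field of Puiseux series over $C$, with valuation ring $\mathfrak o$ and maximal ideal $\mathfrak m$. It is algebraically closed and has infinite transcendence degree over $C$. For $a\in X(C)$, let $\mathbb D(a)\subset X(\Omega)$ be the set of points reducing to $a$. Fix a chain $(x_j)$ through an $S$-free point.

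Choose $u_1,\dots,u_r\in\mathbb D(x_0)$ algebraically independent over $C$. Choose $\eta\in\mathbb D(0)$ transcendental over $C(u)$, and put $\epsilon=1/\phi(\eta)$. By taking $\eta$ close enough to $0$, we arrange that
$$\epsilon,\qquad\epsilon\,\phi(x_0-u_i),\qquad\epsilon\,\phi(u_i+\eta-u_k)\quad(k\ne i)$$
all lie in $\mathfrak m$. The point $(u,\epsilon)$ is generic over $C$.

Suppose that $B_{u,\epsilon}$ has an invariant line over $\Omega(X)$. This is a morphism $s:X_\Omega\to\mathbb P^{m-1}$ with
$$s(f(y))=B(y)s(y)\tag{4}$$
at every nonsingular point $y$ of $B$. Let $\bar s(y)\in\mathbb P^{m-1}(C)$ be the reduction of $s(y)$.

The function $\bar s$ is constant on $\mathbb D(a)$ for all but finitely many $a$. To see this, take an affine open $\operatorname{Spec}\mathcal A\subset X$. Give $s$ coordinates in $\mathcal A\otimes_C\mathfrak o$ whose reductions in $\mathcal A$ are not all zero. Then $\bar s$ is constant on $\mathbb D(a)$ whenever these reductions do not all vanish at $a$.

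For $j\ne0$ and $y\in\mathbb D(x_j)$, the matrix $B(y)$ lies in $GL_m(\mathfrak o)$ and reduces to $A(x_j)$. By Hensel's lemma, $f$ maps $\mathbb D(x_j)$ bijectively onto $\mathbb D(x_{j+1})$. So by (4), for $j\neq 0$, the function $\bar s$ is constant on $\mathbb D(x_j)$ if and only if it is constant on $\mathbb D(x_{j+1})$. Starting from both ends of the chain, we find that $\bar s$ has a constant value $s_0$ on $\mathbb D(x_0)$ and a constant value $s_1$ on $\mathbb D(x_1)$.

Now reduce (4) at $y=x_0$ and at $y=u_i+\eta$. This gives
$$A(x_0)s_0=s_1=A(x_0)\exp(e_i(x_0))s_0 .$$
So each unipotent matrix $\exp(e_i(x_0))$ preserves the line $s_0$, and hence each $e_i(x_0)$ kills it. This contradicts $x_0\notin S$.

**Step 3: specialization.** By Riemann–Roch, a line with $h(s)\le h_0$ has a generator with entries in $H^0(X,\mathcal O((h_0+1)[0]))$. By Chevalley's theorem, the parameters $(u,\epsilon)$ admitting an invariant line with such a generator form a constructible set $Z$ defined over $C$. By Step 2, $Z$ is not Zariski dense.

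Choose $u_1,\dots,u_r\in J(C)$ successively, and then $\epsilon\in C^\times$.

* If $d\ge2$, take $u_i$ free for $S\cup T\cup\{u_1,\dots,u_{i-1}\}$.
* If $d=1$, take $u_i$ of infinite order modulo the subgroup generated by $\Lambda$, $(S\cup T)\cap J$ and $u_1,\dots,u_{i-1}$. That subgroup has rank less than $\kappa$. Since $\tau\in\Lambda$, such a point is also free for the same set.

There are infinitely many choices at each stage, so the resulting tuples are Zariski dense. Take one outside $Z$. By Step 1, $B_{u,\epsilon}$ has no invariant line at all. ∎

## 4. Proof of Theorem A

Say that an affine group scheme $\Gamma$ has **property (L)** if every homomorphism $\Gamma\to H$ lifts along every surjection of algebraic groups $G\to H$ with connected kernel.

Let $F$ be $K$ or one of the difference fields in Lemma 3.1. It is a $C_1$ field of characteristic $0$. We use three theorems of Steinberg and Springer [Se, III.2.2–2.4]:

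* torsors under connected linear $F$-groups are trivial;
* semisimple $F$-groups are quasi-split;
* a surjection $G\to H$ induces a surjection $H^1(F,G)\to H^1(F,H)$.

A *d-connection with group $G$* is a $G$-torsor $P$ over $F$ with an isomorphism $\Phi:P\to\sigma^*P$. By the correspondence between torsors and fibre functors [DM, Theorem 3.2], this is the same as an exact tensor functor $V\mapsto M_V$ from representations of $G$ to difference modules. Since $C$ is algebraically closed, isomorphism classes of d-connections correspond to conjugacy classes of homomorphisms $\Gamma_F\to G$.

**Lemma 4.1.** *$\Gamma_F$ has property (L).*

*Proof.* Let $(\bar P,\bar\Phi)$ correspond to $\beta:\Gamma_F\to H=G/N$. Lift $\bar P$ to a $G$-torsor $P$. The automorphisms of $P$ over $\bar P$ form an $F$-group $\mathcal N$ which is a form of $N$. The lifts $P\to\sigma^*P$ of $\bar\Phi$ form an $\mathcal N$-torsor, so there is a lift $\Phi$ over $F$. The corresponding homomorphism lifts a conjugate of $\beta$. Conjugating by an element of $G(C)$ makes it lift $\beta$. ∎

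*Proof of Theorem A.* Suppose that $1\ne N_1\subsetneq N$ is connected and normal in $G$. By induction on $\dim N$, solve the problem for $G/N_1\to H$, obtaining $\gamma_1$. Then solve it for $G\to G/N_1$, $\gamma_1$ and $\Delta\cap\ker\gamma_1$. The resulting $\gamma(\Delta)$ contains $N_1$ and maps onto $N/N_1$, so it equals $N$.

We may therefore assume that $N$ is minimal among nontrivial connected normal subgroups of $G$. Then $N$ is a vector group, a torus or semisimple. Any lift $\gamma$ has $G=\gamma(\Gamma_K)N$, and $\gamma(\Delta)\subset N$ is normalized by $\gamma(\Gamma_K)$. By minimality, it suffices to find a lift such that
$$\gamma(\Delta)^\circ\text{ is nontrivial and normalized by }N.\tag{5}$$

Take $P$, $\Phi$ and $\mathcal N$ as in Lemma 4.1. Every $n\in\mathcal N(K)$ gives a lift, corresponding to $\Phi\circ n$. If $M_V$ has matrix $A$ for $\Phi$, it has matrix $An$ for $\Phi\circ n$.

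Choose matrices for the modules defining $\Delta$, and let $T$ be the set of all their singular points. Then $|T|<\kappa$, and we may enlarge $T$ by finite sets. Lemma 2.2 applies to $\Delta$ along any chain through a $T$-free point.

**Vector groups.** Take $V$ faithful and $0\ne e\in\operatorname{Lie}\mathcal N\subset\mathrm{Mat}_m(K)$. Add to $T$ the singular points of $A$ and the zeros and poles of $e$. Let $u$ be $T$-free. Choose $\phi\in K$ with $u$ as its only pole and with $\phi e$ vanishing on $\partial$, and put $n=\exp(\phi e)$.

Since $\phi e=\log n$ is a polynomial in $n$, the matrix $n$ is singular at $u$. So $u$ is the only singular point of $An$ on a chain through $u$. By (1) and Lemma 2.2, $\gamma(\Delta)$ is infinite. As $N$ is commutative, (5) holds.

**Tori.** Take $V$ faithful. Let $\pi:Y\to X$ be a Galois cover whose function field $L$ splits $\mathcal N$. Let $\lambda$ be a nontrivial cocharacter of $\mathcal N_L$, diagonalized by $R\in GL_m(L)$, and let $w>0$ be the largest absolute value of its weights. Fix $y'\in Y(C)$. Add to $T$ the point $\pi(y')$, the branch points of $\pi$, the singular points of $A$, and the images of the singular points of $R$.

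Take a chain through a $T$-free point $u$, and a point $y$ over $u$. Choose $g\in L$ with $y$ as its only pole and with $g(y')=0$. Put
$$n=\prod_{\theta\in\mathrm{Gal}(L/K)}\theta(\lambda(g))\in\mathcal N(K).$$
At a point $z$ over the chain, $\delta_z(\lambda(g))=w|v_z(g)|$. Subadditivity and (1) show that the module with matrix $An$ satisfies
$$\delta\ \ge\ w\Big(|v_y(g)|-\sum_{z\ne y\text{ over the chain}}v_z(g)\Big).$$
The right side is positive, because the zero $y'$ does not lie over the chain. Again (5) follows.

**Semisimple groups.** Let $\mathfrak n=\operatorname{Lie}N$ and
$$V=\bigoplus_k\ \wedge^k\mathfrak n\,/\,(\wedge^k\mathfrak n)^N .$$
Then $V^N=0$, and $V$ contains $\mathfrak n$. Since $\mathcal N$ is quasi-split, it has two opposite Borel subgroups over $K$. Bases of the Lie algebras of their unipotent radicals give nonzero nilpotent generators $e_1,\dots,e_r$ of $\operatorname{Lie}\mathcal N$. Because $V^N=0$, their common kernel in $M_V$ is zero.

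Add to $T$ the singular points of $A$ and the zeros and poles of the $e_i$. Take $n=\prod\exp(\phi_ie_i)$ from Proposition 3.2. On a chain through $u_1$, the only singular point of $An$ is $u_1$. By (1) and Lemma 2.2, $W=\operatorname{Lie}\gamma(\Delta)$ has dimension $k>0$.

The line $\wedge^kW$ is stable under $\gamma(\Gamma_K)$, while $V$ has no stable line. So $\wedge^kW$ maps to zero in $V$, which means that $N$ fixes it. Hence $N$ normalizes $W$, and (5) holds. ∎

## 5. The free product decomposition

For an algebraic group $G$, let $G^u$ be the subgroup generated by its unipotent elements. It is connected, its radical is $R_u(G)$, and $G/G^u=Q(G)$. For an affine group scheme put $\Gamma^u=\ker(\Gamma\to Q(\Gamma))$. Subgroups and quotients of virtually toric groups are virtually toric. Hence a homomorphism $\Gamma\to\Gamma'$ maps $\Gamma^u$ into $\Gamma'^u$, and a surjection $\Gamma\to G$ maps $\Gamma^u$ onto $G^u$.

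Call $G$ *good* if the semisimple group $G^u/R_u(G)$ is simply connected. Then every isogeny from a connected group onto $G^u$ is an isomorphism.

**Lemma 5.1.** *(a) If $G\subset\prod G_i$ maps onto each of finitely many good groups $G_i$, then $G$ is good.*

*(b) If $\Gamma$ has (L), every algebraic quotient $H$ of $\Gamma$ is dominated by a good algebraic quotient.*

*Proof.* (a) The group $G^u/R_u(G)$ embeds in $\prod G_i^u/R_u(G_i)$. Its simply connected cover maps onto each factor with connected kernel, and such a kernel is a product of simple factors. The intersection of these kernels is finite and is a product of simple factors, so it is trivial.

(b) We use the standard $z$-extension construction. Let $\mathsf S$ be the simply connected cover of $H^u/R_u(H)$, with centre $\mathsf Z$. Write $\operatorname{Aut}\mathsf S=(\mathsf S/\mathsf Z)\rtimes\Theta$, where $\Theta$ is finite and preserves a maximal torus $\mathsf T$. The surjection
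$$\mathsf E=\big((\mathsf S\times\mathsf T)/\mathsf Z\big)\rtimes\Theta\longrightarrow\operatorname{Aut}\mathsf S$$
has kernel $\mathsf T$, and $\mathsf E^u=\mathsf S$. By (L), $\Gamma\to H$ lifts to $H\times_{\operatorname{Aut}\mathsf S}\mathsf E$. Let $G$ be the image. Then $G^u\subset H^u\times_{\mathsf S/\mathsf Z}\mathsf S$ is finite over $H^u$ and maps onto $\mathsf S$. So $G^u/R_u(G)\to\mathsf S$ is an isogeny, and hence an isomorphism. ∎

Call $\Gamma$ *saturated* if:

1. it has at most $\kappa$ isomorphism classes of representations;
2. it has (L);
3. the statement of Theorem A holds for $\Gamma$ whenever $N=N^u$.

By §4, $\Gamma_K$ is saturated. The next proof is a back-and-forth argument in the style of Iwasawa's freeness theorem; compare [W1].

**Proposition 5.2.** *If $\Gamma_1,\Gamma_2$ are saturated and $Q(\Gamma_1)\cong Q(\Gamma_2)$, then $\Gamma_1\cong\Gamma_2$.*

*Proof.* Identify both quotients with one group $Q$. A *matching* is a family $(H_i)_{i\in I}$ of good groups, with surjections from $\Gamma_1$ and from $\Gamma_2$, such that $\Gamma_1$ and $\Gamma_2$ have the same image $\mathcal H$ in $Q\times\prod H_i$. The empty family is a matching, and so is an increasing union of matchings.

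We show that a matching with $|I|<\kappa$ can be extended by any good quotient $\rho:\Gamma_1\to G$. Put $N=\rho(\ker(\Gamma_1\to\mathcal H))$. By Goursat's lemma, the image of $\Gamma_1$ in $\mathcal H\times G$ is $\mathcal H\times_{G/N}G$.

The map $\mathcal H\to G/N$ factors through the image $H$ of $\mathcal H$ in the product of an algebraic quotient of $Q$ and finitely many $H_i$. By Lemma 5.1(a), $H$ is good. Put $G'=H\times_{G/N}G$, which is a quotient of $\Gamma_1$. The kernel $N$ of $G'\to H$ is the image of a subgroup of $\Gamma_1^u$, so it lies in $G'^u$. Thus $G'^u/N^\circ\to H^u$ is an isogeny with kernel $N/N^\circ$, and $N$ is connected. Being normal in $G'^u$, the group $N$ has a unipotent radical equal to its radical, so $N=N^u$.

Let $\beta$ be the composite $\Gamma_2\to\mathcal H\to G/N$. Let $\Delta$ be the common kernel of $\beta$ and the maps $\Gamma_2\to H_i$; it is large. By saturation, $\beta$ has a lift $\rho':\Gamma_2\to G$ with $\rho'(\Delta)=N$. Then $\rho'(\Delta^u)=N^u=N$, and $\Delta^u$ maps trivially to $\mathcal H$. So the image of $\Gamma_2$ in $\mathcal H\times G$ is also $\mathcal H\times_{G/N}G$. This extends the matching.

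The same holds with $\Gamma_1$ and $\Gamma_2$ exchanged. Each group has at most $\kappa$ algebraic quotients. An induction of length $\kappa$, with fewer than $\kappa$ members at every intermediate stage, gives a matching containing all good quotients of both. By Lemma 5.1(b), both groups then map isomorphically onto $\mathcal H$. ∎

**Lemma 5.3.** *(a) The groups $\mathbb Z^{\rm alg}$, $\mathbb G_a$ and $\mathbb G_m$ have (L). Property (L) passes to free products, and from $\Gamma$ to $Q(\Gamma)$.*

*(b) If $\Gamma$ has (L) and at most $\kappa$ classes of representations, then $\Gamma*\mathbb G_a^{*\kappa}$ is saturated and $Q(\Gamma*\mathbb G_a^{*\kappa})=Q(\Gamma)$.*

*Proof.* (a) For $\mathbb Z^{\rm alg}$, lift an element. For $\mathbb G_a$, lift a nilpotent element of $\operatorname{Lie}H$ and take the nilpotent part. For a free product, lift on each factor, lifting trivial maps trivially.

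For $\mathbb G_m$ and $Q(\Gamma)$, replace $H$ by the image and $G$ by its preimage, so that $H$ is virtually toric. Let $\mathsf B$ be a Borel subgroup of $N$. Its normalizer in $G$ maps onto $H$ with kernel $\mathsf B$. The normalizer has solvable identity component, and its unipotent radical lies in $\mathsf B$. By Mostow's theorem it has a Levi subgroup $G_1$. This group is virtually toric and maps onto $H$ with connected kernel.

A lift $\Gamma\to G_1$ factors through $Q(\Gamma)$. In the case of $\mathbb G_m$, the map $G_1\to H$ is a surjection of tori with connected kernel, so it splits.

(b) Conditions 1 and 2 are clear. For condition 3, start with any lift of $\beta$. All but fewer than $\kappa$ copies of $\mathbb G_a$ lie in $\Delta$. Since $N=N^u$, we can redefine the lift on finitely many of these copies so that their images generate $N$. Finally, every homomorphism from $\mathbb G_a$ to a virtually toric group is trivial. ∎

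Apply Lemma 5.3 to $Q(\Gamma_K)$, and then apply Proposition 5.2. This gives $\Gamma_K\cong Q(\Gamma_K)*\mathbb G_a^{*\kappa}$, the first part of Theorem C.

## 6. The classical cases

### Proof of Theorem B

The first assertion follows from Theorem A applied to $G\to G/G^\circ$. For the table we compute $\Pi=\Gamma_K/\Gamma_K^\circ$. Finite $\Pi$-sets correspond to finite étale $K$-algebras $L$ with an algebra isomorphism $L\cong\sigma^*L$.

In the five rows put $U=\mathbb A^1,\mathbb G_m,\mathbb G_m,X,X$, respectively. Then $f:U\to U$ is finite étale, so the finite branch set $\mathcal B\subset U$ of $L$ satisfies $f^{-1}\mathcal B=\mathcal B$. It is therefore empty. If $d\ge2$ this follows by counting, and if $d=1$ it holds because $f$ has no periodic point in $U$.

So $L$ is a finite étale cover of $U$. Now $\pi_1(U)=\hat{\mathbb Z}^k$ with $k=0,1,1,2,2$. The map $f$ acts on it by multiplication by $p$, where we put $p=1$ if $d=1$. A finite $\Pi$-set is therefore a finite set with commuting permutations $a_1,\dots,a_k$ and a permutation $b$ satisfying $ba_ib^{-1}=a_i^p$. Thus $\Pi$ is the profinite completion of the group with this presentation, and the table follows.

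For the last assertion we use induction on $\dim G$. Let $N$ be a minimal nontrivial connected normal subgroup. Let $\bar A\in(G/N)(K)$ have Galois group $G/N$ and value $1$ at $0$ and $\infty$. By Steinberg's theorem it lifts to $A\in G(K)$. By smoothness, it also has formal lifts with value $1$ at each of the two points. The smooth rational variety $N$ satisfies weak approximation. So after multiplying $A$ by an element of $N(K)$, we have $A(0)=A(\infty)=1$.

Run the proof of Theorem A with the trivial torsor and this lift. In the vector and semisimple cases it gives $n(0)=n(\infty)=1$. If $N$ is a torus, it is central, so $N=\mathbb G_m$. In that case use $n=(x-u)^2/(x+u)^2$ instead. Since $-u\notin q^{\mathbb Z}u$, inequality (1) again gives $\delta>0$. In each case $An$ is the required system. ∎

### End of the proof of Theorem C

The group $\Gamma_0$ has (L), by Lemmas 4.1 and 5.3. It has at most $\kappa$ classes of representations. For $C((x))$ this holds because Lemma 3.1(a) allows every matrix to be truncated. By Lemma 5.3 and Proposition 5.2, it remains to prove
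$$Q(\Gamma_K)\cong Q(\Gamma_0*\mathbb G_m^{*\kappa}).\tag{6}$$

**Characters.** An open normal subgroup of $\Gamma_K$ corresponds to a Galois étale algebra $L$ with an extension of $\sigma$. Its representations are the difference modules over $L$. So its character group is $L^\times_\sigma$, where the subscript denotes the cokernel of $\sigma-1$. Let $\tilde K$ be the union of these algebras. Then $Q(\Gamma_K)$ is an extension of $\Pi$ by the pro-torus with character module
$$X^*(\Gamma_K^\circ)=\tilde K^\times_\sigma .$$
This description holds for every $K$, and also for $C((x))$.

In our three cases, $\tilde K$ comes from a pro-étale $\Pi$-torsor $\tilde U\to U$. At each finite level, the components are copies of $\mathbb A^1$, or of $\mathbb G_m$ with a root of $x$ as coordinate. Every divisor is the divisor of a unique normalized function. Here normalized means a ratio of monic polynomials for the shift, and equal to $1$ over $x=0$ in the other cases. These normalizations are preserved by $\sigma$ and $\Pi$. Hence
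$$X^*(\Gamma_K^\circ)=\mathcal O(\tilde U)^\times_\sigma\ \oplus\ \operatorname{Div}(\tilde U)_\sigma,\tag{7}$$
where $\operatorname{Div}(\tilde U)$ is the direct limit over the finite levels.

**The second summand.** Let $\mathcal C$ be the $\Pi$-module of locally constant functions $\Pi\to\mathbb Z$. Then $\operatorname{Div}(\tilde U)=\bigoplus_{x\in U(C)}\mathcal C_x$ with $\mathcal C_x\cong\mathcal C$. The map $\sigma$ sends $\mathcal C_x$ to $\bigoplus_{f(y)=x}\mathcal C_y$, and each component is an isomorphism. We claim that
$$\operatorname{Div}(\tilde U)_\sigma\cong\mathcal C^{\oplus\kappa}.\tag{8}$$
If $d=1$, there is one summand for each orbit, and (8) follows.

Let $f(x)=x^p$. In each grand orbit, mark the points of its cycle if it has one, and of one forward orbit otherwise. Each $x$ has at most one marked preimage, so we can *select* an unmarked preimage $x'$. Every forward orbit reaches a marked point. So there is a least $j=j(x)\ge0$ such that $f^j(x)$ is not selected, and $j(x')=j(x)+1$. We show that
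$$\operatorname{Div}(\tilde U)=(\sigma-1)\operatorname{Div}(\tilde U)\ \oplus\bigoplus_{y\text{ not selected}}\mathcal C_y .$$

The two terms span, by induction on $j$. Indeed, $\mathcal C_{x'}$ lies in the sum of $(\sigma-1)\mathcal C_x$, $\mathcal C_x$, and the $\mathcal C_y$ for the other preimages $y$ of $x$, which are not selected.

To see that the sum is direct, let $D\ne0$ and take $x$ in its support with $j(x)$ maximal. Then $x'$ is not in the support, so $(\sigma-1)D$ has a nonzero component at $x'$. There are $\kappa$ unselected points, which proves (8).

**The first summand.** We construct $\iota:\Gamma_0\to\Gamma_K$ which is an isomorphism on component groups, and such that $\iota^*$ maps $\mathcal O(\tilde U)^\times_\sigma$ isomorphically onto $X^*(\Gamma_0^\circ)$.

For $qx$ and $x^p$, let $\iota$ be induced by base change to $C((x))$. Finite étale covers of $\mathbb G_m$ are equivalent to finite étale $C((x))$-algebras, so the component groups agree. The unit group of such an algebra is the product of the units on the cover and the principal units. It is enough to check that $\sigma-1$ is bijective on the principal units, which the logarithm identifies with the series without constant term. For $x^p$, the map $\sigma$ is topologically nilpotent on these series. For $qx$, some power $\sigma^l$ multiplies each local coordinate by a number that is not a root of unity. So $\sigma^l-1$, and hence $\sigma-1$, is bijective.

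For the shift, the equations $\sigma(y)=cy$ give an injective homomorphism $c\mapsto\chi_c$ from $C^\times$ to $X^*(\Gamma_K)$. So $\Gamma_K$ maps onto the diagonalizable group with character group $C^\times$. Torsors under affine group schemes over $C$ are trivial [W2], so there is $g\in\Gamma_K(C)$ with $\chi_c(g)=c$ for all $c$. Define $\iota$ by $\iota(1)=g$.

The $\chi_c$ with $c$ a root of unity are the characters of $\Pi=\hat{\mathbb Z}$, so the component groups agree. At the level $L=K^l$, taking the product identifies $((C^\times)^l)_\sigma$ with $C^\times$ and sends $\chi_c$ to $c^l$. Hence the $\chi_c$ identify $\mathcal O(\tilde U)^\times_\sigma$ with $C^\times/\text{torsion}=X^*((\mathbb Z^{\rm alg})^\circ)$, as required.

**Conclusion.** Let $\mathbb T\subset Q(\Gamma_K)^\circ$ be the common kernel of the first summand in (7). It is a normal pro-torus with character module $\mathcal C^{\oplus\kappa}$. The map $\iota$ induces an isomorphism $Q(\Gamma_0)\to Q(\Gamma_K)/\mathbb T$, so
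$$Q(\Gamma_K)=\mathbb T\rtimes Q(\Gamma_0).$$

Let $G$ be virtually toric. A homomorphism from this semidirect product to $G$ consists of a homomorphism $\Gamma_0\to G$ and a $\Pi$-equivariant map $X^*(G^\circ)\to\mathcal C^{\oplus\kappa}$. Evaluation at $1\in\Pi$ identifies equivariant maps $X^*(G^\circ)\to\mathcal C$ with linear forms on $X^*(G^\circ)$, that is, with cocharacters of $G$.

The data are therefore a homomorphism $\Gamma_0\to G$ and $\kappa$ cocharacters, almost all trivial. This is exactly a homomorphism $\Gamma_0*\mathbb G_m^{*\kappa}\to G$. The identification is natural in $G$, which proves (6) and Theorem C. ∎
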